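\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\lessapprox}
\newcommand{\fr}{\mathfrak}
\newcommand{\js}[2]{\Big(\frac{#1}{#2}\Big)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Bounded gaps between Gaussian primes\\ with a square coordinate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Friedlander and Iwaniec proved that $a^2+b^4$ is prime infinitely often. We prove the analogue of the Maynard--Tao theorem for these primes: for any admissible set $\{h_1,\dots,h_k\}$, there are $\gg x^{3/4}(\log x)^{-k}$ pairs $(a,b)$ with $a^2+b^4\le x$ for which $\gg\log k$ of the numbers $(a+h_j)^2+b^4$ are prime. In particular, for some $h\ge1$ the polynomials $a^2+b^4$ and $(a+h)^2+b^4$ are simultaneously prime infinitely often. We also find infinitely many primes $p=a^2+b^4$ for which $p+2$ has a bounded number of prime factors. Both results come from a Bombieri--Vinogradov theorem for a minorant of the Friedlander--Iwaniec primes.
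\end{abstract}

\section{Introduction}

The polynomial $a^2+b^4$ represents only $O(x^{3/4})$ integers up to $x$. Nevertheless, Friedlander and Iwaniec \cite{FI} showed in 1998 that
\begin{equation}\label{eq:FI}
\sum_{a^2+b^4\le x}\Lambda(a^2+b^4)\sim Cx^{3/4}
\end{equation}
for an explicit $C>0$. Equivalently, there is the expected number of Gaussian primes $a+ib^2$. Primes have since been found in other thin polynomial sequences, including $a^3+2b^3$ (Heath-Brown \cite{HB2}), $a^2+p^4$ (Heath-Brown and Li \cite{HBL}), $a^2+(b^2+1)^2$ (Merikoski \cite{Mer1}), and $f(a,b^2)$ for quadratic forms $f$ (Xiao \cite{Xiao}).

Each of these theorems concerns one polynomial at a time. Schinzel's hypothesis predicts much more. Call a finite set $\HH\subset\Z$ \emph{admissible} if it misses a residue class modulo $2$ and modulo each prime $p\equiv1\pmod 4$. This says exactly that $\prod_{h\in\HH}((a+h)^2+b^4)$ has no fixed prime divisor, and one then expects all the factors to be prime for infinitely many $(a,b)$. To our knowledge, this has not been shown for any set with more than one element.

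For linear polynomials, the first result of this kind was Zhang's theorem on bounded gaps between primes \cite{Zha}. Maynard \cite{May} and Tao then showed that among any $k$ admissible linear forms, $\gg\log k$ are simultaneously prime infinitely often. Their theorem was extended to number fields by Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{CHLPT}. Vatwani \cite{Vat} proved that $a^2+b^2$ and $(a+h)^2+b^2$ are both prime infinitely often for some $1\le h\le246$, and Thorner \cite{Tho} found bounded gaps between primes $a^2+b^2$ with $a+ib$ in a narrow sector. In these results the primes considered have positive density among all primes.

The Maynard--Tao sieve needs equidistribution in residue classes, on average over moduli up to a power of $x$. The formula \eqref{eq:FI} is known in fixed progressions \cite{FI,FI2}, but its proof relies on a Siegel--Walfisz estimate and saves only logarithms. Merikoski \cite{Mer2} has treated primes $a^2+c^2\le x$ with $c$ in a general set, which may lie in a progression to a large modulus. His quasi-explicit formula requires more than $x^{2/5}$ values of $c$, whereas the squares supply only $x^{1/4}$.

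In this paper we establish the required equidistribution for a minorant of the primes $a^2+b^4$. This leads to our main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\HH=\{h_1,\dots,h_k\}$ be admissible. Then there is $c_1=c_1(\HH)>0$ such that, for all large $x$, there are
\[
\gg_\HH \frac{x^{3/4}}{(\log x)^k}
\]
pairs of positive integers $(a,b)$ with $a^2+b^4\le x$ for which more than $c\log k$ of the numbers
\[
(a+h_1)^2+b^4,\ \dots,\ (a+h_k)^2+b^4
\]
are prime, and none of these numbers has a prime factor below $x^{c_1}$.
\end{theorem}

\begin{cor}\label{cor:gaps}
\begin{enumerate}[(i)]
\item There is an absolute constant $C$ such that for every $m\ge1$, infinitely many horizontal segments of length $e^{Cm}$ contain at least $m$ Gaussian primes whose imaginary part is a positive square.
\item The integers $h\ge1$ for which $a^2+b^4$ and $(a+h)^2+b^4$ are simultaneously prime infinitely often have positive lower density.
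\end{enumerate}
\end{cor}

As with bounded gaps between rational primes, the method does not identify a particular $h$. The same equidistribution theorem also gives an approximation to the twin prime conjecture.

\begin{theorem}\label{thm:twin}
There is an absolute constant $r$ such that, for large $x$, there are $\gg x^{3/4}(\log x)^{-2}$ primes $p=a^2+b^4\le x$ for which $p+2$ has at most $r$ prime factors.
\end{theorem}

Our minorant is of the kind produced by Harman's sieve \cite{Har}, which was applied to related sequences in \cite{HBL,Mer1}. Minorants were inserted into the Maynard--Tao sieve by Baker and Irving \cite{BI}, and by Alweiss and Luo \cite{AL}, who combined this with the counting argument of Pintz \cite{Pin}; we do the same. From \cite{FoI,FI} we take the treatment of linear sums, the reduction of bilinear sums to a lattice point problem, and the use of reciprocity and the Jacobi--Kubota symbol for large divisors.

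The main new step is a comparison, with a power saving, between the sequence $a+ib^2$ and a dense sequence built from the major arcs of the squares. Subtracting the dense sequence removes exactly the terms for which \cite{FI} needs the Siegel--Walfisz theorem. We arrange for the coefficients in our bilinear sums to factor once more, and then no further hypothesis on them is needed. Congruence conditions can therefore be absorbed into the coefficients.

Section~\ref{sec:back} fixes notation and states the equidistribution theorem. Section~\ref{sec:sums} evaluates the sieve sums, and Section~\ref{sec:dens} deduces the results above. The equidistribution theorem is proved in Section~\ref{sec:proof}.

\section{Notation and Background}\label{sec:back}

Throughout, $X$ is large, $Y=X^{1/2}$ and $\LL=\log X$. We write $\ee(t)=e^{2\pi it}$, and $m\sim M$ for $M<m\le2M$ in ranges of summation. The notation $F\lp G$ means $|F|\le X^{o(1)}G$, and a quantity is \emph{negligible} if it is $O_B(X^{-B})$ for every $B$. The indicator function of the rational primes is $1_{\rm pr}$. The \emph{content} of a nonzero Gaussian integer is the greatest common divisor of its coordinates, and the integer is \emph{primitive} if its content is $1$.

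Fix a smooth $V\ge0$ supported in $[1,2]$ with $\int V=1$. For $n\in\Z[i]$ put
\[
W(n)=V\Big(\frac{\Re n}Y\Big)V\Big(\frac{\Im n}Y\Big),\qquad
A(n)=\begin{cases}2b\,W(n)&\text{if }\Im n=b^2,\ b\ge1,\\0&\text{otherwise.}\end{cases}
\]
Thus $A(n)\ll X^{1/4}$, and $2X\le|n|^2\le8X$ on the support of $W$.

For periodic functions and sets, $\E$ and $\PP$ refer to $n=a+ib^2$ with $a,b$ independent and uniform modulo the period. If $\phi$ is bounded and has period $q\le X^{1/8}$, Poisson summation in $a$ and $b$ shows that
\begin{equation}\label{eq:mean}
\sum_nA(n)\phi(n)=X\,\E\phi
\end{equation}
up to a negligible error. A direct count gives
\begin{equation}\label{eq:unit}
\PP(p\nmid|n|^2)=\prod_{\fr p\mid p}\Big(1-\frac1{N\fr p}\Big).
\end{equation}

For squarefree $q$, a \emph{$K$-set modulo $q$} is a set of the form
\[
\Omega=\{n:\ n\bmod p\in\Omega_p\text{ for all }p\mid q\},\qquad \Omega_p\subset\Z[i]/p\Z[i],\quad|\Omega_p|\le Kp.
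\]
Our equidistribution theorem is as follows.

\begin{theorem}\label{thm:bv}
There is an absolute constant $0<\theta<1/20$ such that, for large $X$, there is a function $\rho$ on $\Z[i]$ with the following properties:
\begin{enumerate}[(i)]
\item $\rho(n)\le1_{\rm pr}(|n|^2)$ whenever $W(n)\ne0$;
\item $M:=\sum_n\rho(n)W(n)\ge\dfrac2\pi\cdot\dfrac X\LL$;
\item for all $K,B\ge1$,
\[
\sum_{q\le X^\theta}\mu^2(q)K^{\omega(q)}\max_\Omega\Big|\sum_{n\in\Omega}\rho(n)A(n)-M\,\PP\big(n\in\Omega\bigm|(|n|^2,q)=1\big)\Big|\ll_{K,B}\frac X{\LL^B},
\]
where $\Omega$ runs over the $K$-sets modulo $q$.
\end{enumerate}
\end{theorem}

We use four results from the literature. For $f$ on $\mathbb R^k$ let
\[
I(f)=\int f^2,\qquad J_l(f)=\int\Big(\int f\,dt_l\Big)^2\prod_{j\ne l}dt_j .
\]
The first result follows from \cite[Proposition~4.3]{May} by approximation in $L^2$.

\begin{lemma}[Maynard]\label{lem:Mk}
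There is $c_0>0$ such that for every $k\ge1$, some smooth $f$, compactly supported in the open simplex $t_j>0$, $\sum t_j<1$, satisfies $\sum_lJ_l(f)>c_0(\log k)I(f)$.
\end{lemma}

\begin{lemma}[Fouvry--Iwaniec {\cite{FoI}}; see {\cite[Lemma~3.2]{FI}}]\label{lem:LS}
For any complex numbers $x_l$,
\[
\sum_{m\sim M_1}\ \sum_{\nu^2+1\equiv0\,(m)}\Big|\sum_{|l|\le N}x_l\,\ee\Big(\frac{\nu l}m\Big)\Big|^2\ll(M_1+N)\sum_l|x_l|^2 .
\]
\end{lemma}

\begin{lemma}[Heath-Brown {\cite[Corollary~4]{HB1}}]\label{lem:HB}
If $|x_d|,|y_e|\le1$ and $\epsilon>0$, then
\[
\sum_{d\le D_1,\ 2\nmid d}\ \sum_{e\le E_1}x_dy_e\js ed\ll_\epsilon(D_1E_1)^{\epsilon}\big(D_1E_1^{1/2}+D_1^{1/2}E_1\big).
\]
\end{lemma}

\begin{lemma}[Mitsui {\cite{Mit}}]\label{lem:PNT}
Let $B\ge1$ and $q\le(\log x)^B$. The number of Gaussian primes of norm at most $x$, in a given invertible class modulo $q$ and a given sector of angle $\vartheta$, is
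\[
\frac{2\vartheta}{\pi}\cdot\frac{\operatorname{Li}(x)}{|(\Z[i]/q\Z[i])^\times|}+O_B\Big(\frac x{(\log x)^B}\Big).
\]
\end{lemma}

Because of the last lemma, our implied constants are ineffective.

\section{Estimates on the Weighted Sums}\label{sec:sums}

We treat two systems of polynomials together:
\begin{enumerate}[(a)]
\item $P_j(n)=|n+h_j|^2$ for $1\le j\le k$, with $\HH$ admissible;
\item $k=2$, $P_1(n)=|n|^2$ and $P_2(n)=|n|^2+2$; here we put $h_1=0$.
\end{enumerate}
Let $\zeta_j$ be the Dedekind zeta function of $\mathbb Q(i)$, except that $\zeta_2$ is the Riemann zeta function in case (b). Write $r_j(p)$ for its $p$th coefficient, $\zeta_{j,p}$ for its Euler factor, and $\kappa_j$ for its residue at $1$. Then
\begin{equation}\label{eq:local}
\PP(p\mid P_j)=\frac{r_j(p)}p+O(p^{-3/2}),\qquad \PP(p\mid P_j,\ p\mid P_l)\ll p^{-2}\quad(j\ne l).
\end{equation}
The first estimate follows from \eqref{eq:unit}, or from Hasse's bound for $a^2+b^4+2=0$. For the second, in case (a) and for large $p$, the congruence $P_j\equiv P_l$ determines $a$ and leaves at most four values of $b$. In case (b) it is trivial. Hence
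\[
\fr S=\prod_p\PP(p\nmid P_1\cdots P_k)\prod_j\zeta_{j,p}(1)
\]
converges absolutely. It is positive. In case (a) take $b=1$ if $p\equiv3\pmod4$, and otherwise take $b=0$ and use admissibility. In case (b) take $(a,b)=(1,1)$ if $p=3$, and $(1,0)$ otherwise. Put $C_0=\fr S/(\kappa_1\cdots\kappa_k)$.

Let $f$ be as in Lemma~\ref{lem:Mk}. For $t\in[0,\infty)^k$ set $F(t)=\int_{t_1}^\infty\cdots\int_{t_k}^\infty f$, and extend $F$ to a smooth compactly supported function on $\mathbb R^k$. With $R=X^{\theta/2}$, our weights are
\[
\nu(n)=\Bigg(\sum_{d_j\mid P_j(n)\ \forall j}\mu(d_1)\cdots\mu(d_k)\,F\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_k}{\log R}\Big)\Bigg)^2 .
\]
Only terms with $d_1\cdots d_k\le R$ occur. In this section and the next, implied constants may depend on the system and on $f$.

\begin{prop}\label{prop:sums}
We have
\begin{align}
\sum_nA(n)\nu(n)&=(C_0+o(1))\frac{X}{(\log R)^k}I(f),\label{eq:S1}\\
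\sum_{n:\ p\mid P_j(n)}A(n)\nu(n)&\ll\frac{(\log p)^2}{p\LL^2}\cdot\frac X{\LL^k}\qquad(p\le R).\label{eq:Sp}
\end{align}
For every $l$ in case (a), and for $l=1$ in case (b),
\begin{equation}\label{eq:S2}
\sum_nA(n)\nu(n)1_{\rm pr}(P_l(n))\ge\Big(\frac\theta4C_0+o(1)\Big)\frac{X}{(\log R)^k}J_l(f).
\end{equation}
\end{prop}

\begin{proof}
We use the Fourier method of \cite{Pol}. Expanding the square and applying \eqref{eq:mean} to each term, we see that the sum in \eqref{eq:S1} is $X\,\E\nu$ up to a negligible error. Write
\[
F(t)=\int\widehat F(\tau)\prod_je^{-(1+i\tau_j)t_j}\,d\tau
\]
with $\widehat F$ a Schwartz function, and put $s_j=(1+i\tau_j)/\log R$ and $s_j'=(1+i\tau_j')/\log R$. By the Chinese Remainder Theorem,
\[
\E\nu=\iint\widehat F(\tau)\widehat F(\tau')\prod_p\E\Big[\prod_{j:\,p\mid P_j}(1-p^{-s_j})(1-p^{-s_j'})\Big]d\tau\,d\tau'.
\]
By \eqref{eq:local}, the product over $p$ equals
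\[
G(s,s')\prod_j\frac{\zeta_j(1+s_j+s_j')}{\zeta_j(1+s_j)\zeta_j(1+s_j')},
\]
where $G$ is an Euler product with factors $1+O(p^{-3/2})$ for $\Re s_j,\Re s_j'\ge0$. Thus $G$ is bounded and continuous, and $G(0,0)=\fr S$. The zeta quotient is $O(\LL^{3k})$, so we may restrict to $|\tau|,|\tau'|\le\LL^{1/2}$. There it is asymptotic to $\prod_js_js_j'/(\kappa_j(s_j+s_j'))$. Since
\[
\iint\widehat F(\tau)\widehat F(\tau')\prod_j\frac{(1+i\tau_j)(1+i\tau_j')}{2+i\tau_j+i\tau_j'}\,d\tau\,d\tau'=\int_{[0,\infty)^k}(\partial_1\cdots\partial_kF)^2=I(f),
\]
we obtain \eqref{eq:S1}. Imposing $p\mid P_j$ changes only the Euler factor at $p$, which becomes $O(p^{-1}|s_js_j'|\log^2p)$. This gives \eqref{eq:Sp}.

For \eqref{eq:S2}, we may replace $A(n)$ by $A(n+h_l)$ with an error $\lp X^{1/2}$. Let $\nu_l$ be defined like $\nu$, but with $d_l=1$. If $P_l(n)$ is a prime exceeding $R$, then $\nu(n)=\nu_l(n)$. As $\nu_l\ge0$, Theorem~\ref{thm:bv}(i) bounds our sum from below by
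\[
\sum_nA(n+h_l)\rho(n+h_l)\nu_l(n).
\]
Expand the square. Each term restricts $n+h_l$ to a $2$-set modulo a squarefree $q\le R^2$, and at most $4^{k\omega(q)}$ terms give the same $q$. By Theorem~\ref{thm:bv}(iii) the sum is $M\,\E_l\nu_l+O_B(X\LL^{-B})$, where $\E_l$ is the mean conditioned, at each prime $p$, on $p\nmid P_l$.

The estimates \eqref{eq:local} for the other indices survive this conditioning. By \eqref{eq:unit}, the conditioning supplies the factor $\zeta_{l,p}(1)$ in $\fr S$. The computation above, in $k-1$ variables, therefore gives
\[
\E_l\nu_l=(C_0\kappa_l+o(1))(\log R)^{1-k}J_l(f).
\]
Finally $\kappa_l=\pi/4$, so $\kappa_lM\ge X/(2\LL)=\theta X/(4\log R)$.
\end{proof}

\section{Density of Prime Clusters}\label{sec:dens}

For $0<\gamma<1$, call $n$ \emph{rough} if no $P_j(n)$ has a prime factor $p\le R^\gamma$. Summing \eqref{eq:Sp} gives
\begin{equation}\label{eq:rough}
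\sum_{n\text{ not rough}}A(n)\nu(n)\ll\gamma^2X\LL^{-k}.
\end{equation}
If $n$ is rough and $A(n)\ne0$, then each $P_j(n)$ has $O(1/\gamma)$ prime factors, and so $A(n)\nu(n)\ll_\gamma X^{1/4}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X=x/8$ and $c=\theta c_0/4$. By Proposition~\ref{prop:sums} and Lemma~\ref{lem:Mk},
\[
\sum_nA(n)\nu(n)\Big(\sum_{l=1}^k1_{\rm pr}(P_l(n))-c\log k\Big)\gg X\LL^{-k}.
\]
The bracket is at most $k$. By \eqref{eq:rough}, the same lower bound therefore holds for the sum over rough $n$, once $\gamma$ is small enough in terms of $\HH$. Each term of that sum is $O(X^{1/4})$, so $\gg X^{3/4}\LL^{-k}$ terms are positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
For (i), take $k=\lceil e^{m/c}\rceil$ and let $\HH$ consist of the first $k$ primes above $k$. This set is admissible and has diameter $O(k\log k)$. For (ii), fix $k$ with $c\log k\ge1$. For each $t\ge1$ the set $\{jt\,k!:0\le j<k\}$ is admissible, so one of the numbers $jt\,k!$ with $1\le j<k$ has the required property. Each $h$ arises in this way from fewer than $k$ values of $t$.
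\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twin}]
Use system (b), with $X=x/8$ and $f\ge0$ not identically zero. By \eqref{eq:S2} and \eqref{eq:rough}, for a small absolute $\gamma$ there are $\gg X^{3/4}\LL^{-2}$ rough $n$ with $A(n)\neq0$ and $|n|^2$ prime. Each prime arises from at most two such $n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bv}}\label{sec:proof}

The notation of Sections~\ref{sec:sums} and~\ref{sec:dens} is no longer in force. We fix a small absolute constant $0<\eps<10^{-3}$, then a constant $\delta>0$ that is sufficiently small in terms of $\eps$, and put
\[
D=X^\delta .
\]
The letter $\eta$ denotes a positive constant depending only on $\eps$ and $\delta$, which may change from line to line. Exponents written $O(1)$ in powers of $D$ are absolute.

\subsection{A dense model}

For $\xi\in\mathbb Q/\Z$ with exact denominator $d$, let $g(\xi)=d^{-1}\sum_{b\bmod d}\ee(\xi b^2)$, so that $|g(\xi)|^2\le2/d$. Put
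\[
\sigma_d(c)=\sum_{k\bmod d,\ (k,d)=1}g\Big(\frac kd\Big)\ee\Big(-\frac{kc}d\Big).
\]
Let $S(c)=2\sqrt c\,V(c/Y)$ if $c$ is a square, and $S(c)=0$ otherwise. Define the real functions
\[
S^\sharp(c)=V(c/Y)\sum_{d\le D}\sigma_d(c),\qquad S^\flat=S-S^\sharp .
\]
We have $A(n)=V(\Re n/Y)S(\Im n)$, and we define $A^\sharp$ and $A^\flat=A-A^\sharp$ from $S^\sharp$ and $S^\flat$ in the same way. Since $S^\sharp\ll D^{3/2}$,
\begin{equation}\label{eq:norms}
\sum_c|S^\flat(c)|\ll YD^{3/2},\qquad\sum_c|S^\flat(c)|^2\ll Y^{3/2}.
\end{equation}
Given $c$, there are $\lp Y/D^2$ integers $1\le a\le 2Y$ with $(a,c)>D^2$. Hence
\begin{equation}\label{eq:content}
\sum_{n\text{ of content}>D^2}|A^\flat(n)|\lp XD^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:poisson}
Let $\phi^{(j)}\ll_j(D^4/Y)^j$ for $j\ge0$, let $I=\int V(c/Y)\phi(c)\,dc$, and let $\xi$ have exact denominator $d$. Up to negligible errors,
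\begin{align*}
\sum_cS(c)\phi(c)\ee(\xi c)&=g(\xi)I&&\text{if }d\le X^{1/8},\\
\sum_cS^\sharp(c)\phi(c)\ee(\xi c)&=1_{d\le D}\,g(\xi)I&&\text{if }d\le X^{1/2-\eps/2}.
\end{align*}
\end{lemma}

\begin{proof}
For the first formula, write $c=b^2$ and apply Poisson summation to $b$ in each class modulo $d$. For the second, apply it to $c$. Any fraction other than $\xi$ with denominator at most $D$ is at distance at least $1/(dD)\ge D^5/Y$ from $\xi$.
\end{proof}

\subsection{Linear sums}

\begin{prop}\label{prop:typeI}
For $q\le D$,
\[
\sum_{0<|w|^2\le8X^{3/4-\eps}}\ \max_{z_0}\Big|\sum_{z\equiv z_0\,(q)}A^\flat(wz)\Big|\ll X^{1-\eta}.
\]
\end{prop}

\begin{proof}
Write $w=tw'$ with $t\ge1$ and $w'$ primitive of norm $m$. By \eqref{eq:content} we may assume $t\le D^2$. The multiples of $w'$ are the numbers $a+ic$ with $a\equiv\nu c\pmod m$, where $0\le\nu<m$ and $\nu^2\equiv-1\pmod m$. Each pair $(m,\nu)$ comes from four values of $w'$. As $z$ runs over a class modulo $q$, the number $w'z=a+ic$ runs over the solutions of
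\[
c\equiv c_0\pmod q,\qquad a\equiv\nu c+jm\pmod{qm}
\]
for some $c_0$ and $j$ modulo $q$. By Poisson summation in $a$, the inner sum is
\[
\sum_h\ee\Big(\frac{hj}q\Big)\int V\Big(\frac{tqmy}Y\Big)\ee(-hy)\,dy\sum_{c\equiv c_0\,(q)}S^\flat(tc)\,\ee\Big(\frac{h\nu c}{qm}\Big).
\]

For $h=0$, detect the class of $tc$ modulo $tq$ by additive characters. Lemma~\ref{lem:poisson} shows that this term is negligible if $tq\le D$, and that otherwise it is
\[
\ll\frac{Y}{tqm}\cdot\frac Y{tq}\sum_{d\mid tq}d^{1/2}\lp\frac{X}{tmD^{1/2}}.
\]
The sum of this over $t$, $m$ and $\nu$ is $\lp XD^{-1/2}$.

For $h\ne0$, fix $t$, $c_0$, $j$ and a range $m\sim M_1$, at the cost of a factor $D^{O(1)}$. Terms with $|h|>H:=D^4M_1/Y$ are negligible, and $y$ lies in an interval of length $O(Y/M_1)$. For fixed $y$, the sum over $h$ and $c$ has the form $\sum_lx_l\,\ee(\nu l/qm)$, where $l=hc\ll HY$ and the $x_l$ do not depend on $m$ or $\nu$. By \eqref{eq:norms}, $\sum|x_l|^2\lp HY^{3/2}$. Split $l$ into classes modulo $q$, and apply Cauchy's inequality and Lemma~\ref{lem:LS}. The total is
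\[
\lp D^{O(1)}\frac Y{M_1}\,M_1^{1/2}\big(M_1\cdot M_1Y^{1/2}\big)^{1/2}=D^{O(1)}Y^{5/4}M_1^{1/2}\ll D^{O(1)}X^{1-\eps/2}.\qedhere
\]
\end{proof}

\subsection{Sums of Jacobi symbols}

Put $\Delta=\Delta(z_1,z_2)=\Im(\bar z_1z_2)$. If $z_1$ is primitive and $\Delta\ne0$, there is a unique class $\lambda=\lambda(z_1,z_2)$ of rational integers modulo $\Delta$ with
\[
z_2\equiv\lambda z_1\pmod\Delta .
\]
It is invertible when $z_2$ is also primitive. We shall use the following facts.
\begin{enumerate}[(F1)]
\item Given $\Delta$ and a primitive $z_1$ with $|z_1|^2\asymp N$, there are $O(1)$ choices of $z_2$ with $|z_2|^2\ll N$. Indeed, any two choices differ by an integer multiple of $z_1$.
\item For primitive $z_1,z_2$ with $\Delta\neq0$, the map $w\mapsto(\Im wz_1,\Im wz_2)$ has determinant $\pm\Delta$. It therefore takes $\Z[i]$ onto the lattice
\[
\Gamma(\Delta,\lambda)=\{(c_1,c_2)\in\Z^2:c_2\equiv\lambda c_1\ (\mathrm{mod}\ \Delta)\}.
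\]
In particular $(\Re z_1,\Re z_2)$ and $(\Im z_1,\Im z_2)$ form a basis of this lattice.
\item A symmetric convex set of area $\mathcal A$ that contains a basis of $\Gamma(\Delta,\lambda)$ contains $O(\mathcal A/|\Delta|)$ of its points, by Pick's theorem. Hence $O(N^2/\Delta^2)$ primitive pairs with $|z_1|^2,|z_2|^2\ll N$ have given values of $\Delta\neq0$ and $\lambda$.
\end{enumerate}

The first lemma deals with divisors of $\Delta$ that are neither very small nor very large. It plays the role of \cite[Sections~11--15]{FI}.

\begin{lemma}\label{lem:middle}
Let $1\le U\le N\le X$. Let $f_1,f_2$ be bounded functions on the primitive $z$ with $N<|z|^2\le4N$. Let $x_d,y_e$ be bounded and supported on $d,e>U$ with $d$ odd. Then, for an absolute constant $c_2>0$,
\[
T:=\sum_{z_1,z_2}f_1(z_1)f_2(z_2)\sum_{de=|\Delta|}x_dy_e\js\lambda d\lp N^2U^{-c_2}.
\]
\end{lemma}

\begin{proof}
We may assume $d\sim D_1$ and $e\sim E_1$, with $D_1,E_1\ge U$ and $D_1E_1\le4N$. Denote the innermost sum by $k(z_1,z_2)$. It is defined for arbitrary $z_2$, vanishes when $\Delta=0$, and is $\lp1$. For a suitable smooth compactly supported $\phi\geq0$, Cauchy's inequality gives
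\begin{equation}\label{eq:cs}
|T|^2\ll N\sum_{z_1,z_1'}\Big|\sum_z\phi(z/\sqrt N)\,k(z_1,z)\overline{k(z_1',z)}\Big|.
\end{equation}
Let $m=\Delta(z_1,z_1')$, and let $G$ be a small power of $U$ to be chosen. By (F1), the pairs with $|m|<N/G$ contribute $\lp N^4/G$ to \eqref{eq:cs}. Assume from now on that $|m|\ge N/G$.

Let $\alpha=\lambda(z_1,z_1')$ and $\alpha'=\lambda(z_1',z_1)$, taken in $[0,|m|)$, so that $\alpha'$ is determined by $\alpha$ and $m$. Put $\Delta=\Delta(z_1,z)$ and $\Delta'=\Delta(z_1',z)$. The numbers $z_1$ and $(z_1'-\alpha z_1)/m$ form a basis of $\Z[i]$. Writing $z$ in this basis, we find that $z\mapsto(\Delta,\Delta')$ is a bijection onto the solutions of $\Delta'\equiv\alpha\Delta\pmod m$, that $z=(\Delta z_1'-\Delta'z_1)/m$, and that
\[
\lambda:=\lambda(z_1,z)=\frac{\alpha\Delta-\Delta'}m,\qquad\lambda':=\lambda(z_1',z)=\frac{\Delta-\alpha'\Delta'}m .
\]

Open the two kernels, with $|\Delta|=de$ and $|\Delta'|=d'e'$. Write $d=d_0d_1$, where $d_0\mid m^\infty$ and $(d_1,m)=1$, and factor $e,d',e'$ in the same way. There are $\lp1$ choices for $d_0,e_0,d_0',e_0'$. By (F1), terms in which one of these exceeds $G$ contribute $\lp N^4/G$. We fix $d_0,e_0,d_0',e_0'\le G$, the signs of $\Delta$ and $\Delta'$, and the classes of $d_1$ and $d_1'$ modulo $4$.

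As a function of $\log|\Delta|$ and $\log|\Delta'|$, the weight $\phi(z/\sqrt N)$ has derivatives of order $j$ that are $O_j(G^j)$. So in our dyadic ranges it is an integral of $|\Delta|^{i\tau}|\Delta'|^{i\tau'}$ against a function that is $O(G^3(1+|\tau|+|\tau'|)^{-3})$, uniformly in $z_1,z_1'$. We fix $\tau,\tau'$ and absorb these factors into the coefficients. The sum over $z$ then depends on $z_1,z_1'$ only through $(m,\alpha)$, and by (F3) each $(m,\alpha)$ occurs $O(G^2)$ times.

Fix $m$, and let $Q=|m|d_0d_0'$. The function
\[
\Theta_\alpha(d_1e_1,d_1'e_1')=1_{m\mid\alpha\Delta-\Delta'}\js\lambda{d_0}\js{\lambda'}{d_0'}
\]
has period $Q$ in both arguments. For units $u,u'$ modulo $Q$ it satisfies
\[
\Theta_\alpha(u,u')=\js u{d_0d_0'}\Theta_\alpha(1,u'/u).
\]
For a given unit $\nu$, there are at most $d_0e_0\le G^2$ values of $\alpha$ with $\Theta_\alpha(1,\nu)\ne0$. The remaining symbols are
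\[
\js\lambda{d_1}\js{\lambda'}{d_1'}=\js{-m\Delta'}{d_1}\js{m\Delta}{d_1'}.
\]
By quadratic reciprocity, this is $\big(\frac{e_1'}{d_1}\big)\big(\frac{e_1}{d_1'}\big)1_{(d_1,d_1')=1}$ times a product of functions of one variable each. Remove the coprimality condition by a sum over $l\mid(d_1,d_1')$, and rename $d_1/l,e_1,d_1'/l,e_1'$ as $d,e,d',e'$. The sum over $\alpha$ of the absolute values is then at most $G^2\sum_l\sum_{\nu\bmod Q}|T_l(\nu)|$, where
\[
T_l(\nu)=\sum_{\substack{d,d'\le2D_1/l,\ e,e'\le2E_1\\ d'e'\equiv\nu de\ (Q)}}a_db_ea'_{d'}b'_{e'}\js{e'}d\js e{d'}.
\]
Here the coefficients are bounded and independent of $\nu$, all variables are coprime to $Q$, and $d,d'$ are odd.

By Parseval's identity,
\[
\sum_\nu|T_l(\nu)|^2=\frac1{\varphi(Q)}\sum_{\chi\bmod Q}|\mathcal B(\chi)|^2|\mathcal B'(\chi)|^2,\qquad
\mathcal B(\chi)=\sum_{d,e'}a_db'_{e'}\bar\chi(d)\chi(e')\js{e'}d,
\]
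where $\mathcal B'$ is the corresponding sum over $d'$ and $e$. Lemma~\ref{lem:HB} gives $\mathcal B'(\chi)\lp N(lU)^{-1/2}$. The mean of $|\mathcal B(\chi)|^2$ is bounded by the number of solutions of $d\tilde e\equiv\tilde de\pmod Q$, which is $\lp(N/l)(1+N/Q)\ll GN/l$. Therefore
\[
\sum_\nu|T_l(\nu)|\lp G^{O(1)}N^2U^{-1/2}l^{-1}.
\]
Summing over $l$ and over the $O(N)$ values of $m$, we obtain
\[
|T|^2\lp N^4\big(G^{O(1)}U^{-1/2}+G^{-1}\big).
\]
The lemma follows on choosing $G$.
\end{proof}

For very large divisors we use the symbol
\[
\langle z_1,z_2\rangle=\js{\lambda}{\Delta_{\rm odd}},
\]
where $\Delta_{\rm odd}$ is the largest odd divisor of $|\Delta|$. The next two lemmas adapt \cite[Sections~17--21]{FI}. The function $\Psi$ below is the Jacobi--Kubota symbol in suitable coordinates.

\begin{lemma}\label{lem:spin}
Fix a closed sector of angle less than $\pi$ and two nonzero classes modulo $2$, possibly equal. There is a function $\Psi$ with values $\pm1$, defined on the primitive $z$ in this sector and these classes, with the following property. If $\Delta(z_1,z_2)\ne0$ and $2^j\,\|\,\Delta$, then
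\[
\langle z_1,z_2\rangle\Psi(z_1)\Psi(z_2)
\]
depends only on $j$ and on $z_1,z_2$ modulo $2^{j+3}$. It equals $1$ if $z_1\equiv z_2\pmod8$.
\end{lemma}

\begin{proof}
The primitive vectors in any nonzero class modulo $2$ have a dense set of directions. So there is a primitive linear form $r$ on $\Z[i]$ that is positive on the sector and odd on both classes. Complete it to coordinates $(r,s)$ with $\Delta=r_1s_2-r_2s_1$, and put $\Psi(z)=\big(\frac sr\big)$.

Replacing $s$ by $s+kr$ changes none of the symbols, so we may assume $s_1,s_2>0$. We may then replace $r$ by $r+8ks$ for any $k\ge0$, which also preserves $r_1$ and $r_2$ modulo $8$. As $z_1$ is primitive, we can choose $k$ so that $(r_1,\Delta)=1$. Then $(r_2,\Delta)=(r_1,r_2)=1$ too.

Since $\lambda r_1\equiv r_2\pmod\Delta$, we have $\langle z_1,z_2\rangle=\big(\frac{r_1r_2}{\Delta_{\rm odd}}\big)$. By reciprocity, this equals
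\[
\js\Delta{r_1r_2}=\js{-r_2s_1}{r_1}\js{r_1s_2}{r_2}=\js{-1}{r_1}(-1)^{(r_1-1)(r_2-1)/4}\,\Psi(z_1)\Psi(z_2)
\]
multiplied by
\[
\js2{r_1r_2}^j(-1)^{(r_1r_2-1)(\Delta/2^j-1)/4}.
\]
Both assertions follow.
\end{proof}

For $w\ne0$, the set of $z$ with $W(wz)\ne0$ lies in a sector of angle less than $\pi/2$. We use this sector in Lemma~\ref{lem:spin}.

\begin{lemma}\label{lem:spinsum}
Let $X^{\eps/2}\le N_1,N_2\le X^{1/2}$. Let $\beta,\gamma$ be bounded and supported on $|u|^2\sim N_1$ and $|v|^2\sim N_2$. Suppose that each is supported in a single class modulo $8$, and that $uv$ then lies in one of the two classes chosen in Lemma~\ref{lem:spin}. There is $\eta_0>0$, depending only on $\eps$, such that
\[
\Sigma:=\sum_{uv\text{ primitive}}\beta(u)\gamma(v)W(wuv)\Psi(uv)\ll N_1N_2X^{-\eta_0}.
\]
\end{lemma}

\begin{proof}
We may assume that $u$ and $v$ are primitive. Then $uv$ is primitive if and only if $(u,v^*)=1$, where $v^*$ is the odd part of the ideal $(\bar v)$. For $u'\ne\pm u$ we have $\Delta(uv,u'v)=|v|^2\Delta(u,u')$, and $\lambda=\lambda(uv,u'v)$ satisfies $u'\equiv\lambda u$ modulo $\bar v\Delta(u,u')$. All prime factors of $v^*$ have degree one. So if $uv$ and $u'v$ are primitive and lie in the sector, Lemma~\ref{lem:spin} gives
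\[
\Psi(uv)\Psi(u'v)=\langle uv,u'v\rangle=\langle u,u'\rangle\js{uu'}{v^*},
\]
with the quadratic residue symbol of $\Z[i]$. The right side vanishes if $uv$ or $u'v$ is not primitive.

Apply Cauchy's inequality in $v$ and fix $u'$. Expand $W(wuv)$ in unitary characters of $\mathbb C^\times$, which separates the variables at bounded cost. We get
\[
|\Sigma|^2\ll N_1N_2^2+N_1N_2\sup|\mathcal B|,\qquad\mathcal B=\sum_{u,v}x_uy_v\js u{v^*},
\]
where the supremum is over bounded coefficients.

Let $j=\lceil12/\eps\rceil$ and $Z_1=(2N_1)^j\ge X^6$. H\"older's inequality in $v$, followed by Cauchy's inequality in the product $\tilde u$ of $j$ copies of $u$, gives
\[
|\mathcal B|^{2j}\lp N_2^{2j-2}Z_1\sum_{v,v'}\Big|\sum_{|\tilde u|^2\le Z_1}\js{\tilde u}{v^*v'^*}\Big|.
\]
The ideal $v^*v'^*$ is a square for $\lp N_2$ pairs. For every other pair the symbol has mean zero and period $O(N_2^2)$, so the inner sum is $O(N_2^2Z_1^{1/2})=O(Z_1/N_2)$. Hence $\mathcal B\lp N_1N_2^{1-1/(2j)}$, and the lemma follows.
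\end{proof}

\subsection{Trilinear sums}

\begin{prop}\label{prop:disp}
Let $N=N_1N_2$, where $N_1,N_2\ge X^{\eps/2}$ and $X^{1/4+\eps/2}\le N\le X^{1/2-\eps}$. For bounded $\beta,\gamma$ supported on $|u|^2\sim N_1$ and $|v|^2\sim N_2$,
\[
\sum_w\Big|\sum_{uv\text{ primitive}}\beta(u)\gamma(v)A^\flat(wuv)\Big|^2\ll NX^{1-\eta}.
\]
\end{prop}

\begin{proof}
For primitive $z$ put $f_0(z)=\sum_{uv=z}\beta(u)\gamma(v)$, so that $f_0\lp1$. The left side is
\[
\sum_{z_1,z_2}f_0(z_1)\overline{f_0(z_2)}\,\mathcal K(z_1,z_2),\qquad\mathcal K(z_1,z_2)=\sum_wA^\flat(wz_1)A^\flat(wz_2),
\]
where $z_1,z_2$ are primitive with norms in $(N,4N]$. Writing $c_j=\Im wz_j$, we have
\begin{equation}\label{eq:cramer}
\Delta\bar w=c_2z_1-c_1z_2 .
\end{equation}

\emph{Step 1: small determinants.} If $\Delta=0$ then $z_2=\pm z_1$. By \eqref{eq:norms}, these terms contribute
\[
\lp\sum_n|A^\flat(n)|^2\ll X^{5/4}\le NX^{1-\eps/2}.
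\]

Suppose that $0<|\Delta|<N/D^4$, and fix $c_1,c_2\in[Y,2Y]$ and $\Delta$. There are at most $(c_1,\Delta)$ classes $\lambda$ with $(c_1,c_2)\in\Gamma(\Delta,\lambda)$. Since $|w|\ll Y/\sqrt N$, equation \eqref{eq:cramer} places the two basis vectors of (F2) in a rectangle with sides $O(\sqrt N)$ and $O(|\Delta|/\sqrt N)$, centred at the origin and pointing along $(c_1,c_2)$. By (F3) there are $O(1)$ choices of $(z_1,z_2)$ for each $\lambda$, and $w$ is then determined. Summing over $\Delta$ and using \eqref{eq:norms}, we see that these terms contribute
\[
\lp(YD^{3/2})^2N/D^4=NX/D.
\]

\emph{Step 2: evaluation of the kernel.} Let $|\Delta|\ge N/D^4$. By (F2),
\[
\mathcal K=\frac1{|\Delta|}\sum_{\xi\in\Delta^{-1}\Z/\Z}\ \sum_{c_1,c_2}\Phi(c_1,c_2)S^\flat(c_1)S^\flat(c_2)\,\ee(\xi(c_2-\lambda c_1)).
\]
Here $\Phi=V(\Re wz_1/Y)V(\Re wz_2/Y)$, with $w\in\mathbb C$ defined by \eqref{eq:cramer}. Its derivatives of order $j$ are $O_j((D^4/Y)^j)$. Put
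\[
J=\int_{\mathbb C}W(wz_1)W(wz_2)\,dw,\qquad\kappa_d(\lambda)=\sum_{k\bmod d,\ (k,d)=1}g\Big(\frac kd\Big)g\Big(-\frac{\lambda k}d\Big),
\]
so that $J\ll X/N$ and $|\kappa_d|\le2$.

Expanding $S^\flat=S-S^\sharp$ gives four terms. In the three that contain $S^\sharp$, apply Lemma~\ref{lem:poisson} to that variable first. This is allowed because $|\Delta|\le4N$. Only denominators $d\le D$ survive, and we can then apply the lemma to the other variable. Each of the three terms is thus $J\sum_{d\mid\Delta,\,d\le D}\kappa_d(\lambda)$, up to a negligible error. Their signs are $-,-,+$.

The fourth term is the sum of
\[
\Upsilon(b_1,b_2)=4b_1b_2V(b_1^2/Y)V(b_2^2/Y)\Phi(b_1^2,b_2^2)\qquad(b_1,b_2>0)
\]
over the solutions of $b_2^2\equiv\lambda b_1^2\pmod\Delta$. By Poisson summation it equals
\[
\frac1{\Delta^2}\sum_{h\in\Z^2}\widehat\Upsilon\Big(\frac h\Delta\Big)C_\lambda(h),\qquad
C_\lambda(h)=\sum_{\substack{b\in(\Z/\Delta\Z)^2\\b_2^2\equiv\lambda b_1^2}}\ee\Big(\frac{h\cdot b}\Delta\Big).
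\]
We have $\widehat\Upsilon(0)=|\Delta|J$ and $C_\lambda(0)=|\Delta|\sum_{d\mid\Delta}\kappa_d(\lambda)$. Also $\widehat\Upsilon\ll X$, and the terms with $|h|>H:=|\Delta|D^5Y^{-1/2}$ are negligible. Hence, up to a negligible error,
\begin{equation}\label{eq:kernel}
\mathcal K=J\sum_{d\mid\Delta,\ d>D}\kappa_d(\lambda)+O\Big(\frac X{\Delta^2}\sum_{0<|h|\le H}|C_\lambda(h)|\Big).
\end{equation}

The set of $b$ in $C_\lambda(h)$ is invariant under multiplication by units. Averaging over the units produces a Ramanujan sum, which is at most $(\Delta,h\cdot b)$ in absolute value. A given $b$ satisfies the congruence for at most $(\Delta,b_1^2,b_2^2)$ classes $\lambda$. Therefore
\[
\sum_\lambda|C_\lambda(h)|\le\frac1{\varphi(|\Delta|)}\sum_{e,e'\mid\Delta}ee'\,\#\{b:\ e\mid b_1^2,\ e\mid b_2^2,\ e'\mid h\cdot b\}.
\]
Write $e=e_1e_2^2$ with $e_1$ squarefree. The first two conditions say that $e_1e_2$ divides $b_1$ and $b_2$, so the count is $\Delta^2(e',e_1e_2h_1,e_1e_2h_2)/(e_1^2e_2^2e')$. It follows that
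\[
\sum_\lambda|C_\lambda(h)|\lp|\Delta|\operatorname{sq}(\Delta)\,(\Delta,h_1,h_2),
\]
where $\operatorname{sq}(\Delta)^2$ is the largest square dividing $\Delta$.

We have $\sum_{0<|h|\le H}(\Delta,h_1,h_2)\lp H^2$ and $\sum_{0<|\Delta|\le4N}\operatorname{sq}(\Delta)\lp N$. By (F3), each $(\Delta,\lambda)$ comes from $O(D^8)$ pairs $(z_1,z_2)$. The total contribution of the error term in \eqref{eq:kernel} is therefore
\[
\lp D^{18}XN^2/Y\le D^{18}NX^{1-\eps}.
\]

\emph{Step 3: the main term.} By (F1), we may restore the pairs with $0<|\Delta|<N/D^4$ to the main term at a cost $\lp NX/D^4$. The integral defining $J$ is over a disc of area $O(X/N)$. So it suffices to show, for each $w\in\mathbb C^\times$ and with $f(z)=f_0(z)W(wz)$, that
\begin{equation}\label{eq:T}
\sum_{z_1,z_2:\ \Delta\ne0}f(z_1)\overline{f(z_2)}\sum_{d\mid\Delta,\ d>D}\kappa_d(\lambda)\ll N^2X^{-\eta}.
\end{equation}

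The function $\kappa_d$ is multiplicative in $d$, and $\kappa_d(\lambda)=\frac{\varphi(d)}d\big(\frac\lambda d\big)$ for odd $d$. Since $g(k/2^j)$ is unchanged when $k$ is multiplied by an odd square, $\kappa_{2^j}(\lambda)$ depends only on $\lambda$ modulo $(8,2^j)$. Fix the classes of $z_1$ and $z_2$ modulo $8$, and fix the exact power $2^j$ dividing the divisor in \eqref{eq:T}. The inner sum becomes a bounded constant times
\[
\sum_{\substack{de=|\Delta|,\ 2\nmid d\\2^j\mid e,\ d>D/2^j}}\frac{\varphi(d)}d\js\lambda d .
\]
Let $U=D^{1/2}$. If $2^j>U$, the contribution to \eqref{eq:T} is $\lp N^2/U$ by (F1). Otherwise $d>U$, and Lemma~\ref{lem:middle} bounds the terms with $e>U$ by $X^{o(1)}N^2U^{-c_2}$.

It remains to treat $e\le U$. Here we may drop the condition $d>D/2^j$, since only $O(NDU)$ pairs have $|\Delta|\le DU$. Write $\varphi(d)/d=\sum_{l\mid d}\mu(l)/l$. The terms with $l>U$ contribute $\lp N^2/U$.

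Fix $e,l\le U$ with $l$ odd, and fix the classes of $z_1$ and $z_2$ modulo $8el$. These classes decide whether $\Delta/(el)$ is an odd integer. When it is, Lemma~\ref{lem:spin} gives
\[
\js\lambda d=\langle z_1,z_2\rangle\js\lambda{e_{\rm odd}}=\pm\Psi(z_1)\Psi(z_2),
\]
with a sign depending only on $e$ and the classes. The sum over $z_1$ and $z_2$ now factors. Splitting $u$ and $v$ into classes modulo $8el$ and applying Lemma~\ref{lem:spinsum}, we find that the terms with $e,l\le U$ contribute $\lp D^{O(1)}N^2X^{-\eta_0}$ in all. Since $\eta_0$ does not depend on $\delta$, this proves \eqref{eq:T} when $\delta$ is small enough.
\end{proof}

\begin{cor}\label{cor:typeII}
Let $N_1,N_2\ge X^\eps/2$ and $X^{1/4+\eps}\le N_1N_2\le X^{1/2-\eps}$. For any $\alpha,\beta,\gamma\lp1$,
\[
\sum_w\sum_{|u|^2\sim N_1}\sum_{|v|^2\sim N_2}\alpha(w)\beta(u)\gamma(v)A^\flat(wuv)\ll X^{1-\eta}.
\]
\end{cor}

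\begin{proof}
Write $u=t_1cu'$ and $v=t_2\bar cv'$, where $t_1,t_2$ are the contents of $u,v$, and $c$ is a normalized greatest common divisor of $u/t_1$ and $\bar v/t_2$. For fixed $t_1,t_2,c$, the conditions on $u',v'$ are that $cu'$, $\bar cv'$ and $u'v'$ are primitive. We have $uv=tu'v'$ with $t=t_1t_2|c|^2$, and by \eqref{eq:content} we may assume $t\le D^2$.

There are $O(X/N)$ values of $w$, where $N=N_1N_2$. Apply Cauchy's inequality in $w$, and then Proposition~\ref{prop:disp} with $tw$ in place of $w$ and $N/t^2$ in place of $N$. This bounds the sum for fixed $t_1,t_2,c$ by $O(X^{1-\eta}/t)$. The sum of $1/t$ over all the triples is $\lp1$.
\end{proof}

\subsection{The minorant}

Let $Z=X^{1/4-3\eps}$. Put $\psi(n)=1$ if every prime ideal dividing $n$ has norm at least $Z$, and $\psi(n)=0$ otherwise. For $2X\le|n|^2\le8X$ define
\[
\rho(n)=\psi(n)\big(1-\#\{\fr p\mid n:\ N\fr p\le3Y\}\big),
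\]
and let $\rho(n)=0$ elsewhere. A composite $n$ in this range has a prime factor of norm at most $3Y$. A Gaussian prime off the axes has prime norm. This proves part (i) of Theorem~\ref{thm:bv}.

Every $n$ in the support of $\rho$ has at most four prime factors, and $O(X/Z)$ of these $n$ are not squarefree. By Lemma~\ref{lem:PNT}, the primes contribute $(4/\pi+o(1))X/\LL$ to $M$. We measure the other contributions relative to this one. A product of two primes has $\rho=0$ unless both norms are $\asymp Y$, so these products contribute $o(1)$. Products of four primes contribute $O(\eps)$. Products of three primes have $\rho\ge-2$, so they contribute at least
\[
-\frac2{3!}\iint_{\alpha_1,\ \alpha_2,\ 1-\alpha_1-\alpha_2\,\ge\,1/4}\frac{d\alpha_1\,d\alpha_2}{\alpha_1\alpha_2(1-\alpha_1-\alpha_2)}-O(\eps).
\]
The triangle has area $1/32$, and the integrand is at most $32$ on it. The total is therefore at least $2/3-O(\eps)$, which exceeds $1/2$ for small $\eps$. This proves (ii).

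Let $\chi$ be a nonprincipal character of $(\Z[i]/q\Z[i])^\times$ with $q\le\LL^B$. Fixing all prime factors of $n$ but one, and applying Lemma~\ref{lem:PNT} to the last, we also obtain
\begin{equation}\label{eq:SW}
\widehat\rho(\chi):=\sum_n\rho(n)W(n)\chi(n)\ll_{B,B'}X\LL^{-B'}\qquad\text{for every }B'.
\end{equation}

\begin{lemma}\label{lem:decomp}
For $2X\le|n|^2\le8X$, up to an error $O(X^{-10})$, the function $\rho(n)$ is the sum of one term
\[
\sum_{wz=n,\ |w|^2\le8X^{3/4-\eps}}\alpha_0(w)
\]
and an integral, with respect to a measure of total variation $\LL^{O(1)}$, of terms
\[
\sum_{wuv=n,\ |u|^2\sim N_1,\ |v|^2\sim N_2}\alpha(w)\beta(u)\gamma(v).
\]
Here $N_1,N_2$ satisfy the hypotheses of Corollary~\ref{cor:typeII}, and all the coefficients are bounded by the divisor function of $\Z[i]$.
\end{lemma}

\begin{proof}
By M\"obius inversion,
\[
\rho(n)=\sum_{\fr{mdl}=(n)}\vartheta(\fr m)\mu(\fr d).
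\]
Here $\fr d$ is composed of primes of norm less than $Z$, and $\vartheta$ is $1$ at the unit ideal, $-1$ at the primes with $Z\le N\fr p\le3Y$, and $0$ elsewhere. The terms with $N(\fr{md})\le8X^{3/4-\eps}$ give the first sum. In the other terms $N\fr l<X^{1/4+\eps}$, while $N(\fr{ld})\ge2X/(3Y)>X^{1/4+2\eps}$.

Number the prime ideals in order of increasing norm, and write $\fr d=\fr p_1\cdots\fr p_r$ in decreasing order. Among the products $\fr l,\ \fr{lp}_1,\ \fr{lp}_1\fr p_2,\dots$, let $\fr u$ be the first with norm at least $X^\eps$, and let $\fr{uv}$ be the first with norm at least $X^{1/4+2\eps}$. Then $N\fr u<X^{1/4+\eps}$. Consequently
\[
N\fr u\ge X^\eps,\qquad N\fr v>X^\eps,\qquad X^{1/4+2\eps}\le N(\fr{uv})<X^{1/4+2\eps}Z=X^{1/2-\eps}.
\]
Take normalized generators $u,v$, put $w=n/(uv)$, and split $|u|^2$ and $|v|^2$ dyadically.

Five conditions link the three variables: two on the order of the primes $\fr p_j$, two norm inequalities that define $\fr{uv}$, and the inequality $N(\fr{md})>8X^{3/4-\eps}$. Each compares products of positive integers of size $X^{O(1)}$, where every factor is attached to the factorization of just one of $u,v,w$. The truncated Perron formula removes each condition, using a measure of total variation $O(\LL)$ and with an error $O(X^{-20})$.
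\end{proof}

\subsection{Distribution in residue classes}

We now prove part (iii) of Theorem~\ref{thm:bv}. Let $q\le D$. Apply Lemma~\ref{lem:decomp}, and split the variables into classes modulo $q$. For the linear term we use Proposition~\ref{prop:typeI}. In the trilinear terms the congruences become part of the coefficients, and we use Corollary~\ref{cor:typeII}. This gives
\[
\sum_{n\equiv n_0\,(q)}\rho(n)A^\flat(n)\ll q^6X^{1-\eta}
\]
for every $n_0$. Choose $\theta=\min(\delta,\eta/10)$ with this $\eta$. A set $\Omega$ consists of at most $q^2$ classes, so the contribution of $A^\flat$ to (iii) is $\lp X^{1+9\theta-\eta}$. We may therefore replace $A$ by
\[
A^\sharp(n)=W(n)\sum_{d\le D}\sigma_d(\Im n).
\]

Let $\chi$ run over the characters of the groups $(\Z[i]/f\Z[i])^\times$, for rational integers $f\ge1$, that are not induced from a proper rational divisor of $f$. Write $f=f(\chi)$. Every $n$ in the support of $\rho$ is coprime to all rational integers up to $D^2$. For such $n$,
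\[
\sigma_d(\Im n)1_\Omega(n)=\sum_{f(\chi)\mid[d,q]}c_{d,\Omega}(\chi)\chi(n).
\]
The function $\sigma_d$ is multiplicative in $d$, so $c_{d,\Omega}(\chi)=\prod_pc_p$. If $p^j\,\|\,d$, then $c_p$ is the mean of
\[
\sigma_{p^j}(\Im n)1_{\Omega_p}(n)\bar\chi_p(n)
\]
over the units modulo a high power of $p$. Here $\Omega_p$ is the whole ring when $p\nmid q$.

\begin{lemma}\label{lem:coeff}
For the trivial character $\chi_0$ and $q\le D$,
\[
\sum_{d\le D}c_{d,\Omega}(\chi_0)=\PP\big(n\in\Omega\bigm|(|n|^2,q)=1\big).
\]
For every $\chi$,
\[
\sum_{q\le D}\mu^2(q)K^{\omega(q)}\sum_{d\le D}\max_\Omega|c_{d,\Omega}(\chi)|\ll_K\LL^{O_K(1)}f(\chi)^{-1/5}.
\]
\end{lemma}

\begin{proof}
We have $1+\sigma_p(c)=\#\{b\bmod p:b^2\equiv c\}$. Thus $\sigma_2=0$, and $\sigma_p(c)=\big(\frac cp\big)$ for odd $p$. For $j\ge2$, the function $\sigma_{p^j}$ is orthogonal to all functions of period $p^{j-1}$, and its mean square is at most $2$. Moreover $g(k/p^j)$ depends only on $k$ modulo $8p$, so $\sigma_{p^j}(c)=0$ unless $p^{j-1}\mid8c$. The mean of $|\sigma_{p^j}|$ is therefore $O(p^{-(j-1)/2})$.

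Let $p^e\,\|\,f(\chi)$. By orthogonality, $c_p=0$ if $j>\max(e,1)$ or if $e>\max(j,1)$. If $e\ge2$, only $j=e$ remains, and then $c_p\ll p^{-e/4}$. If $e,j\le1$ and $p\mid q$, then $c_p\ll K/p$. If $e,j\le1$ and $p\nmid q$, there are four cases.
\begin{itemize}
\item For $(e,j)=(0,0)$ we have $c_p=1$, and for $(e,j)=(1,0)$ we have $c_p=0$.
\item For $(e,j)=(0,1)$ we have $c_p=0$. For odd $p$ this is seen on multiplying $n$ by a rational quadratic nonresidue.
\item For $(e,j)=(1,1)$, expand $\sigma_p$ in additive characters. There are $p-1$ coefficients, each of size at most $p^{-1/2}$, and each Gauss sum over $\Z[i]/p\Z[i]$ has size at most $p$. Hence $c_p\ll p^{-1/2}$.
\end{itemize}

For $\chi_0$, only the divisors $d$ of $q$ contribute. Their sum is the product over $p\mid q$ of the mean of $(1+\sigma_p(\Im n))1_{\Omega_p}(n)$ over the units. As $1+\sigma_p(\Im n)$ has mean $1$ there, this is the stated probability. The second sum in the lemma is at most
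\[
\prod_{p\le D}\Big(1+O\Big(\frac{K^2}p\Big)\Big)\prod_{p^e\,\|\,f(\chi),\ e\ge1}O_K(p^{-e/4}),
\]
which gives the stated bound.
\end{proof}

By Lemma~\ref{lem:coeff}, the trivial character gives exactly the main term in (iii), and the other characters contribute
\begin{equation}\label{eq:last}
\ll\LL^{O_K(1)}\sum_{1<f(\chi)\le D^2}f(\chi)^{-1/5}|\widehat\rho(\chi)|.
\end{equation}
We claim that
\begin{equation}\label{eq:meanvalue}
\sum_{1<f(\chi)\le D^2}|\widehat\rho(\chi)|\ll X\LL^{O(1)}.
\end{equation}
There are $O(D^6)$ characters in the sum. Apply Lemma~\ref{lem:decomp} once more. The linear term is negligible by Poisson summation, since $z$ has a smooth weight at scale $\gg X^{1/8}$ and $\chi$ has mean zero.

For distinct $\chi,\chi'$, the product $\chi\bar\chi'$ has mean zero and period at most $D^4$. Its sum over $|z|^2\le N$ is thus $O(D^4N^{1/2}+D^8)$. By duality, for $N\gg X^{1/4}$,
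\[
\sum_{f(\chi)\le D^2}\Big|\sum_{|z|^2\le N}a_z\chi(z)\Big|^2\ll N\sum_z|a_z|^2 .
\]
In each trilinear term put $z=uv$, and separate $w$ from $z$ by expanding $W(wz)$ in unitary characters of $\mathbb C^\times$. Both variables have norm $\gg X^{1/4}$, and their coefficients are divisor-bounded. Cauchy's inequality and the last estimate give \eqref{eq:meanvalue}.

Finally, let $B''$ be large in terms of $K$ and $B$. In \eqref{eq:last}, use \eqref{eq:SW} for $f(\chi)\le\LL^{B''}$ and \eqref{eq:meanvalue} for $f(\chi)>\LL^{B''}$. The result is $O_{K,B}(X\LL^{-B})$. This proves (iii) and completes the proof of Theorem~\ref{thm:bv}.\qed

\end{document}
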